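\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\def\NN{{\mathbb N}}
\def\RR{{\mathbb R}}
\def\HH{{\mathbb H}}
\def\cL{{\mathcal L}}
\def\cD{{\mathcal D}}
\def\eps{\varepsilon}
\def\st{\colon\,}
\def\cart{\mathbin{\square}}

\begin{document}

\title{Unit distances, chromatic number, and girth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The \emph{unit distance graph} of a point set joins the pairs at distance $1$.
For $d\ge2$ and every $g$, we prove that some finite subset of $\RR^d$ has a
unit distance graph with girth at least $g$ and with the same chromatic number
as all of $\RR^d$.  In the plane, the largest chromatic number previously
obtained with large girth was $4$, and the existence of a triangle-free
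$5$-chromatic example was open.

Our graphs also have the least degeneracy that their chromatic number allows.
They are found by placing a randomized version of the augmented trees of Alon,
Kostochka, Reiniger, West, and Zhu inside a Cartesian power.  The method
applies to the hyperbolic plane as well.
\end{abstract}

\section{Introduction}

For $S\subseteq\RR^d$, the \emph{unit distance graph} $U(S)$ has vertex set
$S$, with two points adjacent exactly when their distance is $1$.  We write
$\chi(\RR^d)$ for the chromatic number of $U(\RR^d)$.  By the theorem of
de~Bruijn and Erd\H{o}s~\cite{BE}, it is attained by a finite set.  The
Hadwiger--Nelson problem asks for $\chi(\RR^2)$, which is at most $7$.
De~Grey~\cite{dG} raised the lower bound from $4$ to $5$ (see also~\cite{EI}),
and a recent preprint of OpenAI~\cite{OA} raises it to $6$.

The classical examples are built from equilateral triangles.  In 1975,
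Erd\H{o}s asked whether unit distance graphs in the plane become $3$-colorable
when short cycles are forbidden; see~\cite{So} for the history.
Wormald~\cite{Wo} found a $4$-chromatic example with girth $5$, and O'Donnell
later found examples for every girth.

\begin{theorem}[\cite{OD}]\label{thm:od}
For $g\in\NN$, the graph $U(\RR^2)$ has a finite $4$-chromatic subgraph with
girth at least $g$.
\end{theorem}

After de~Grey's result, one may ask whether $4$ can be replaced with $5$.
Soifer~\cite{So} poses the triangle-free case as an open problem, and to our
knowledge even that case has remained unsolved.  There is a similar gap in
high dimension.  Kupavskii~\cite{Ku} obtained exponential chromatic number for
each fixed girth, and Buci\'c and Davies~\cite{BD} obtained $(1.074+o(1))^d$
for arbitrary girth.  With no restriction on cycles, Raigorodskii~\cite{Ra}
proved $\chi(\RR^d)\ge(1.239+o(1))^d$.

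We show that forbidding short cycles costs no colors, in any dimension and
whatever the value of $\chi(\RR^d)$ may be.  A graph is \emph{$k$-degenerate}
if its vertices can be ordered so that each has at most $k$ earlier neighbors.
Such a graph is $(k+1)$-colorable.

\begin{theorem}\label{thm:main}
For $d,k,g\in\NN$ with $d\ge2$ and $k<\chi(\RR^d)$, there is a finite set
$S\subseteq\RR^d$ such that $U(S)$ has chromatic number $k+1$ and girth at
least $g$.  Moreover, $U(S)$ is $k$-degenerate, and its maximum degree is
bounded independently of $g$.
\end{theorem}

Thus the plane contains unit distance graphs of arbitrarily large girth with
chromatic number $5$, by~\cite{dG}, and with chromatic number $6$,
by~\cite{OA}.  Every unit distance in $S$ counts as an edge.

The geometry enters only by supplying many nearly disjoint copies of one
graph.  Let $X$ be a graph with $q$ vertices, where $q\ge2$.  An
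\emph{$m$-frame} for $X$ consists of a set $V$ of $N\ge1$ \emph{points} and a
set $\cL$ of injections from $V(X)$ to $V$, called \emph{lines}, that satisfy
the conditions below.  Two distinct points are \emph{collinear} if they lie on
(the image of) a common line.
\begin{itemize}
\item[(F1)] There are at least $Nm/q$ lines.
\item[(F2)] For $x\in V(X)$ and $v\in V$, at most $m$ lines satisfy $\ell(x)=v$.
\item[(F3)] Two distinct points lie on at most one line.
\item[(F4)] Given two distinct points, at most $2q^4$ points are collinear with both.
\end{itemize}
The \emph{graph of the frame} has vertex set $V$ and edges $\ell(x)\ell(y)$ for
$\ell\in\cL$ and $xy\in E(X)$.

\begin{theorem}\label{thm:frame}
If $k\in\NN$ and a finite graph $X$ is not $k$-colorable, then there is a
constant $\Delta$ with the following property.  For each $g$ and all
sufficiently large $m$, the graph of every $m$-frame for $X$ has a
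$k$-degenerate induced subgraph with chromatic number $k+1$, girth at least
$g$, and maximum degree at most $\Delta$.
\end{theorem}

Section~\ref{sec:trees} contains the proof of Theorem~\ref{thm:frame}.  Its
guiding idea is due to Alon, Kostochka, Reiniger, West, and Zhu~\cite{AKRWZ}.
When the branches of a rooted tree are indexed by colors, a coloring selects a
path from the root, and the position of a node on that path reveals the colors
of its ancestors.  A few edges to ancestors then suffice to forbid prescribed
colors.  Their graphs are abstract, so any desired edge can be added, whereas
we may only select points of a given frame.  We therefore shape the tree
according to $X$ and replace each node with a random layer of points.  Large
girth then comes from the deletion method of Erd\H{o}s~\cite{Er}, in place of
the double induction in~\cite{AKRWZ}.

Several other results are related.  Abstract $k$-degenerate graphs with large
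girth and chromatic number $k+1$ go back to Kostochka and
Ne\v{s}et\v{r}il~\cite{KN}.  Random graphs with layers of very different sizes
were used by Pyber, R\"odl, and Szemer\'edi~\cite{PRS}.  The sparse
incomparability lemma of Ne\v{s}et\v{r}il and R\"odl~\cite{NR} finds a subgraph
with large girth and chromatic number $\chi(X)$ in a blow-up of $X$.  Blow-ups
are not available in the plane, since $U(\RR^2)$ does not contain $K_{2,3}$.

In Section~\ref{sec:appl} we construct frames in Cartesian powers, in Euclidean
spaces, and in the hyperbolic plane.  Section~\ref{sec:sharp} comments on
sharpness and on the limits of the method.

\section{Augmented trees in frames}\label{sec:trees}

Fix a graph $X$ with $q$ vertices that is not $k$-colorable, and let
$[k]=\{1,\dots,k\}$.  We call the vertices of $X$ \emph{roles} and the vertices
of a tree \emph{nodes}.

\begin{definition}\label{def:tree}
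Consider a finite rooted tree in which each node $t$ has a role $x_t$, and each
non-root node $\sigma$ also has a color $c_\sigma\in[k]$ and a \emph{target}
$y_\sigma\in V(X)$.  For a role $z$, let $R_t(z)$ be the set of non-root nodes
with target $z$ on the path from the root to $t$, inclusive.  Let $B_t(z)$ be
the set of their colors.  The tree is an \emph{$X$-tree} if every node $t$
satisfies the following.
\begin{itemize}
\item[(i)] The children of $t$ have distinct colors, and these form the set
$[k]-B_t(x_t)$.
\item[(ii)] If $\sigma$ is a child of $t$, then $x_ty_\sigma\in E(X)$ and
$c_\sigma\notin B_t(y_\sigma)$.
\end{itemize}
\end{definition}

By (ii), the nodes in $R_t(z)$ have distinct colors, so $|R_t(z)|\le k$.

\begin{lemma}\label{lem:tree}
There is an $X$-tree.
\end{lemma}

To see the purpose of the definition, add an \emph{augmenting edge} from each
node $t$ to the parent of each node in $R_t(x_t)$.  Suppose that a $k$-coloring
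$f$ of the nodes is proper on these edges.  As in~\cite{AKRWZ}, start at the
root and always move from $t$ to its child $\sigma$ with $c_\sigma=f(t)$.  When
we reach $t$, all colors of $B_t(x_t)$ appear on its neighbors, so the required
child exists.  The walk never ends, which is impossible.  We will imitate this
argument in a frame.

Fix an $X$-tree, and number its nodes $1,\dots,\nu$ with parents before
children.  Set
\[
K=8q^2(q+5)\nu^2,\qquad \delta_0=\frac1q,\qquad
\delta_{i+1}=\frac{\delta_i^2}{128kqK},\qquad
\eps=\frac{\delta_\nu^2}{256k\nu K^2},\qquad \eps_t=\eps^{\nu+1-t}.
\]
Working down from the root, define for each node $t$ and each child $\sigma$
of $t$
\[
\pi_t(z)=\prod_{\rho\in R_t(z)}w_\rho,\qquad
\pi_t=\prod_{z\in V(X)}\pi_t(z),\qquad
\lambda_t=\frac{\eps_t}{\pi_t(x_t)},\qquad
w_\sigma=\frac{\lambda_t\pi_t}{\pi_t(y_\sigma)}.
\]
Note that $\pi_\sigma=w_\sigma\pi_t$.  Also
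$w_\sigma=\eps_t\prod_{z\notin\{x_t,y_\sigma\}}\pi_t(z)$, so by induction
$w_\sigma\le\eps$.  Let $\lambda=\sum_t\lambda_t$ and
$\Delta=q^2\lambda^2/\eps^{\nu+1}$.  All these numbers are positive, and none
depends on $g$ or $m$.

Now fix $g$, and let $G$ be the graph of an $m$-frame.  Asymptotic notation
refers to $m\to\infty$ and is uniform over frames.  By (F2), there are at most
$Nm$ lines, and $G$ has maximum degree at most $q^2m$.  Let $n=N/m$.  By (F1)
and (F3), a point is collinear with at least $m$ others on average.  Convexity
and (F4) give $Nm(m-1)\le2q^4N^2$, so $n\to\infty$.

Independently for each point $v$ and node $t$, give $v$ the \emph{mark} $t$
with probability $\lambda_t/m$.  The next definition describes how a point can
be adjacent to suitable marked points.

\begin{definition}
A \emph{demand} $D$ of \emph{rank} $t\in[\nu]$ consists of an ordered pair
$(x,y)$ of distinct roles and, for each role $z$ other than $y$, a set $\cD_z$
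of demands whose ranks are distinct and less than $t$.  A line $\ell$
\emph{meets $D$ at $u$} if $\ell(y)=u$, the point $\ell(x)$ has mark $t$, and
for $z\ne y$ each demand in $\cD_z$ is met at $\ell(z)$ by some line.  The
\emph{weight} $w(D)$ is $\lambda_t$ times the product, over $z\ne y$ and
$D'\in\cD_z$, of $w(D')$.
\end{definition}

For a child $\sigma$ of $t$, let $D_\sigma$ be the demand of rank $t$ with pair
$(x_t,y_\sigma)$ and with $\cD_z=\{D_\rho\st\rho\in R_t(z)\}$.  By induction,
its weight is $w_\sigma$.  Let $V_t(z)$ be the set of points at which $D_\rho$
is met for all $\rho\in R_t(z)$.  A \emph{$t$-line} is a line $\ell$ such that
$\ell(z)\in V_t(z)$ for every role $z$.  Let $d_t(v)$ be the number of
$t$-lines with $\ell(x_t)=v$.

We define \emph{layers} $P_1,\dots,P_\nu$ in order, writing $P_{<t}$ for the
union of the layers before $P_t$.  A point is \emph{eligible} for $t$ if it
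lies in $V_t(x_t)$, has no mark less than $t$, and has at most $k$ neighbors in
$P_{<t}$.  The layer $P_t$ consists of the eligible points with mark $t$.  Thus
the layers are disjoint; let $P$ be their union.  Let $Z$ be the set of points
of $P$ that have a neighbor in their own layer, lie on a cycle of length less
than $g$ in $G[P]$, or have more than $\Delta$ neighbors in $P$.  The desired
subgraph will be $G[P-Z]$.

\begin{lemma}\label{lem:counts}
For large $m$, with probability at least $3/4$ the following hold for every
node $t$, role $z$, and child $\sigma$ of $t$.
\begin{itemize}
\item[\rm(a)] $|V_t(z)|\le K\pi_t(z)N$.
\item[\rm(b)] $|P_t|\le K\eps_tn$.
\item[\rm(c)] For at most $K\eps\pi_tNm$ of the $t$-lines $\ell$, the point
$\ell(x_t)$ is not eligible for $t$.
\item[\rm(d)] $\sum_v d_t(v)^2\le K\pi_t^2Nm^2/\pi_t(x_t)$.
\item[\rm(e)] At most $K\eps w_\sigma\pi_t(y_\sigma)N$ pairs of distinct lines
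meet $D_\sigma$ at a common point of $V_t(y_\sigma)$.
\item[\rm(f)] $|Z\cap P_t|\le K\eps\eps_tn$.
\end{itemize}
\end{lemma}

Let $f$ be a function from a subset of $P$ to $[k]$.  For a child $\sigma$ of
$t$, a point $u$ is \emph{$\sigma$-supplied} if some line $\ell$ meets
$D_\sigma$ at $u$ and satisfies $\ell(x_t)\in P_t$ and $f(\ell(x_t))=c_\sigma$.
In that case $u$ has a neighbor with color $c_\sigma$.  A line $\ell$ is
\emph{good for $t$} if $\ell(z)$ is $\rho$-supplied whenever $z\in V(X)$ and
$\rho\in R_t(z)$.  Such a line is a $t$-line.  A node $t$ at depth $i$ is
\emph{reached by $f$} if at least $\delta_i\pi_tNm$ lines are good for $t$.

\begin{lemma}\label{lem:descent}
Outside an event of probability $o(1)$, statements {\rm(a)--(f)} imply the
following.  For every proper $k$-coloring $f$ of $G[P-Z]$, each node reached by
$f$ has a child reached by $f$.
\end{lemma}

We first deduce Theorem~\ref{thm:frame}.  For large $m$, some outcome satisfies
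the conclusions of Lemmas~\ref{lem:counts} and~\ref{lem:descent}.  At the root,
all lines are good and $\pi_1=1$, so by (F1) every coloring reaches the root.
A proper $k$-coloring of $G[P-Z]$ would therefore yield an infinite descending
path in a finite tree.  Hence $G[P-Z]$ is not $k$-colorable.  By the choice of
$Z$, it has girth at least $g$ and maximum degree at most $\Delta$.  Listing
its vertices layer by layer shows that it is $k$-degenerate, so its chromatic
number is exactly $k+1$.

We now turn to the proofs of the lemmas.

\begin{proof}[Proof of Lemma~\ref{lem:tree}]
We grow the tree from the root.  When a node $t$ is created, the sets $B_t(z)$
are already determined.  We claim that some role $x$ has the following
property: each color outside $B_t(x)$ also lies outside $B_t(y)$ for some
neighbor $y$ of $x$.  Otherwise, each role $x$ has a color $c(x)$ that is not
in $B_t(x)$ but is in $B_t(y)$ for all neighbors $y$ of $x$.  Then $c$ is a
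proper $k$-coloring of $X$, a contradiction.

Let $x_t$ be such a role.  For each color $c$ outside $B_t(x_t)$, create a
child with color $c$ whose target is a neighbor $y$ of $x_t$ with
$c\notin B_t(y)$.  Each step down increases $\sum_z|B_t(z)|$ by $1$, so the
process stops by depth $kq$.
\end{proof}

For Lemma~\ref{lem:counts}, we need to know that demands behave like
independent events.

\begin{lemma}\label{lem:demand}
Fix demands $D^1,\dots,D^r$.  Given points $u_1,\dots,u_r$, not necessarily
distinct, let $E$ be the event that there are lines $\ell_1,\dots,\ell_r$ such
that $\ell_i$ meets $D^i$ at $u_i$, and such that $\ell_i\ne\ell_j$ whenever
$i\ne j$, $u_i=u_j$, and $D^i$ and $D^j$ have equal rank.  Then
$\Pr(E)\le\prod_iw(D^i)+o(1)$, uniformly in the points.
\end{lemma}

\begin{proof}
The claim is trivial for $r=0$.  We use induction on the largest rank $t$.  Let
$I$ index the demands of rank $t$, and let $W=\{u_1,\dots,u_r\}$.  For $i\in I$,
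call a line through $u_i$ \emph{exceptional for $i$} if it contains a point
other than $u_i$ that belongs to $W$ or is collinear with a point of
$W-\{u_i\}$.  By (F3) and (F4), there are $O(1)$ exceptional lines.  Hence the
probability that some point on one of them has mark $t$ is $O(1/m)$.

If $E$ occurs and no such point has mark $t$, then no $\ell_i$ with $i\in I$ is
exceptional for $i$.  By (F2), there are at most $m^{|I|}$ candidates for these
lines.  Fix one choice that obeys the distinctness condition.  After deleting
$u_i$ from $\ell_i$, the lines avoid $W$ and are pairwise disjoint.  Indeed,
this follows from (F3) when $u_i=u_j$, and from the definition of exceptional
lines when $u_i\ne u_j$.

For the chosen lines to meet their demands, $|I|$ distinct specified points
must have mark $t$, which has probability $(\lambda_t/m)^{|I|}$.  The remaining
requirements are the demands $D^j$ with $j\notin I$ and the demands in the sets
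$\cD_z$ at the new points.  At each new point these have distinct ranks.  Thus
the remaining requirements form an event of the kind in the lemma, and it
depends only on marks less than $t$.  By the induction hypothesis, its
probability is at most $\lambda_t^{-|I|}\prod_iw(D^i)+o(1)$.  Multiplying and
summing over the $m^{|I|}$ choices gives the bound.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:counts}]
There are at most $(q+5)\nu$ quantities to bound.  We show that, for large $m$,
each has expectation at most $2q^2\nu/K$ times its claimed bound.  The lemma
then follows from Markov's inequality and the choice of $K$.

By Lemma~\ref{lem:demand}, a given point lies in $V_t(z)$ with probability at
most $\pi_t(z)+o(1)$, which handles (a).  This event is independent of the
marks $t$.  Hence a given point lies in $P_t$ with probability at most
$(\eps_t+o(1))/m$, which handles (b).

For (c), fix a line $\ell$, and let $v=\ell(x_t)$.  With probability $1-o(1)$,
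the point $v$ has no mark, and no line through $v$ has two points with the same
mark.  Suppose that this holds, that $\ell$ is a $t$-line, and that $v$ is not
eligible.  Then $v$ has more than $k$ neighbors in $P_{<t}$.  For each
$\rho\in R_t(x_t)$, choose a line meeting $D_\rho$ at $v$; this specifies at
most $k$ marked points.  Some neighbor $v'$ of $v$ lies in a layer $P_s$ with
$s<t$ and is not one of these points.

Let $\ell'$ be the line through $v$ and $v'$, say with $\ell'(x)=v'$ and
$\ell'(y)=v$.  It meets at $v$ the demand of rank $s$ with pair $(x,y)$, with
$\cD_x=\{D_\rho\st\rho\in R_s(x_s)\}$, and with all other sets empty.  This
demand has weight $\lambda_s\pi_s(x_s)$, which equals $\eps_s$ and is at most
$\eps$.  If a line was chosen above for a demand of rank $s$, then it differs
from $\ell'$, since otherwise it would have two points with mark $s$.  We may
thus apply Lemma~\ref{lem:demand} to the new demand together with the demands
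that make $\ell$ a $t$-line.  Summing over $s$, $x$, and $y$, the probability
that $\ell$ is counted in (c) is at most $q^2\nu\eps\pi_t+o(1)$.  There are at
most $Nm$ choices for $\ell$.

For (d), two distinct lines with the same point in role $x_t$ share no other
point.  By Lemma~\ref{lem:demand}, both are $t$-lines with probability at most
$\pi_t^2/\pi_t(x_t)+o(1)$.  There are at most $Nm^2$ such ordered pairs, and
pairs of equal lines contribute at most $Nm$.

For (e), fix a point $u$.  The count there involves pairs of lines, so let
$p=\lambda_t/m$, and sum over the at most $m^2$ ordered pairs of distinct lines
having $u$ in role $y_\sigma$.  The two lines share only $u$.  Their points in
role $x_t$ both have mark $t$ with probability $p^2$.  Independently, by
Lemma~\ref{lem:demand}, both are $t$-lines with probability at most
$\pi_t^2/\pi_t(y_\sigma)+o(1)$.  The expected number of pairs at $u$ is
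therefore at most $w_\sigma^2\pi_t(y_\sigma)+o(1)$.  Recall that
$w_\sigma\le\eps$.

For (f), we count the three kinds of points in $Z$.  Two given points both lie
in $P_t$ with probability at most $(\eps_t^2+o(1))/m^2$, again by
Lemma~\ref{lem:demand}.  Hence the expected number of points of $P_t$ with a
neighbor in $P_t$ is at most $(q^2\eps\eps_t+o(1))n$.  Next, by (F4), $G$ has at
most $2q^4N(q^2m)^{j-2}$ cycles of length $j$.  Each lies in $P$ with
probability at most $(\lambda/m)^j$, so the expected number of points on cycles
of length less than $g$ in $G[P]$ is $O(n/m)$.  Finally, a point has at most
$q^2\lambda$ marked neighbors in expectation, independently of its own marks.
The expected number of points with mark $t$ and more than $\Delta$ marked
neighbors is thus at most $\lambda_tn\cdot q^2\lambda/\Delta$, which is at most
$\eps\eps_tn$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:descent}]
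It suffices to consider one node $t$, say at depth $i$.  Write
$\delta=\delta_i$ and $x=x_t$, and let $m_z=m\pi_t/\pi_t(z)$ for each role $z$.
We will use the identity
\begin{equation}\label{eq:id}
\lambda_t\pi_tN=\eps_tnm_x .
\end{equation}

Given a partial coloring $f$, call a point $u$ \emph{$z$-rich} if at least
$\delta m_z/(4qK)$ lines that are good for $t$ have $u$ in role $z$.  A line
$\ell$ that is good for $t$ is \emph{useful} if $\ell(z)$ is $z$-rich for every
$z$, the point $\ell(x)$ is eligible for $t$, and $d_t(\ell(x))\le4Km_x/\delta$.
The set of useful lines depends only on the marks less than $t$ and on the
restriction of $f$ to $P_{<t}$.

We first show that the layer $P_t$ samples the useful lines fairly for all
colorings at once.  Condition on the marks less than $t$, and assume (b) for
the earlier layers.  Since $\eps_s\le\eps\eps_t$ for $s<t$, the number of
partial colorings of $P_{<t}$ is at most
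\[
(k+1)^{K\nu\eps\eps_tn}\le\exp\left(\frac{\delta^2\eps_tn}{256K}\right).
\]
Fix one of them that has at least $\delta\pi_tNm/4$ useful lines.  Let $Y$ be
the number of useful lines $\ell$ such that $\ell(x)$ has mark $t$.  Grouping
the lines by $\ell(x)$ expresses $Y$ as a sum of independent variables with
values in $[0,b]$, where $b=4Km_x/\delta$.  Its mean $\mu$ is at least
$\delta\lambda_t\pi_tN/4$.  By the Chernoff bound and~\eqref{eq:id},
\[
\Pr(Y<\mu/2)\le\exp\left(-\frac{\mu}{8b}\right)
\le\exp\left(-\frac{\delta^2\eps_tn}{128K}\right).
\]
Since $n\to\infty$, outside an event of probability $o(1)$ we have
\begin{equation}\label{eq:sample}
Y\ge\delta\lambda_t\pi_tN/8
\end{equation}
for every partial coloring with at least $\delta\pi_tNm/4$ useful lines.

Now assume this and (a)--(f).  Let $f$ be a proper $k$-coloring of $G[P-Z]$
that reaches $t$, so at least $\delta\pi_tNm$ lines are good for $t$.  By (a),
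the number of these that fail the richness condition is at most
\[
\sum_zK\pi_t(z)N\cdot\frac{\delta m_z}{4qK}=\frac{\delta\pi_tNm}{4}.
\]
At most $\delta\pi_tNm/4$ fail the eligibility condition, by (c) and
$K\eps\le\delta/4$.  By (d), at most $K\pi_tNm\cdot m_x/b$ fail the last
condition, and this also equals $\delta\pi_tNm/4$.  Hence at least
$\delta\pi_tNm/4$ lines are useful, and~\eqref{eq:sample} applies.

Each line $\ell$ counted by $Y$ has $\ell(x)\in P_t$.  By (f), at most
$K\eps\eps_tnb$ of them have $\ell(x)\in Z$.  By~\eqref{eq:id} and
$\eps\le\delta^2/(64K^2)$, this is at most $\delta\lambda_t\pi_tN/16$.  Thus
there is a color $c$ and a set $\cL'$ of at least $\delta\lambda_t\pi_tN/(16k)$
useful lines $\ell$ with $\ell(x)\in P_t-Z$ and $f(\ell(x))=c$.

For such a line, $\ell(x)$ has a neighbor of each color in $B_t(x)$, because
$\ell$ is good for $t$.  Since $f$ is proper, $c\notin B_t(x)$.  Therefore $t$
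has a child $\sigma$ with $c_\sigma=c$; let $y=y_\sigma$.  Each line
$\ell\in\cL'$ meets $D_\sigma$ at $\ell(y)$, and the point $\ell(y)$ lies in
$V_t(y)$, is $\sigma$-supplied, and is $y$-rich.

The number of distinct points $\ell(y)$ with $\ell\in\cL'$ is at least $|\cL'|$
minus the number of pairs in $\cL'$ that give the same point.  We have
$\lambda_t\pi_t=w_\sigma\pi_t(y)$ and $K\eps\le\delta/(32k)$.  By (e), there are
thus at least $\delta w_\sigma\pi_t(y)N/(32k)$ distinct such points.  A line
that is good for $t$ and has one of these points in role $y$ is good for
$\sigma$.  By richness, the number of lines good for $\sigma$ is at least
\[
\frac{\delta w_\sigma\pi_t(y)N}{32k}\cdot\frac{\delta m_y}{4qK}
=\frac{\delta^2}{128kqK}\,w_\sigma\pi_tNm=\delta_{i+1}\pi_\sigma Nm .
\]
Hence $f$ reaches $\sigma$.
\end{proof}

\section{Applications}\label{sec:appl}

\subsection{Cartesian powers}

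The \emph{Cartesian product} $G\cart H$ has vertex set $V(G)\times V(H)$, with
two pairs adjacent when they agree in one coordinate and are adjacent in the
other.  Let $X^m$ be the product of $m$ copies of $X$.  A graph with large
chromatic number need not have subgraphs with large girth and large chromatic
number; see the account of Nguyen and Walczak~\cite{NW}.  Its powers always do.

\begin{theorem}\label{thm:power}
If a finite graph $X$ is not $k$-colorable, then for each $g$ and all large
$m$, the graph $X^m$ has a $k$-degenerate induced subgraph with chromatic
number $k+1$, girth at least $g$, and maximum degree bounded in terms of $X$
and $k$.
\end{theorem}

\begin{proof}
Let $V=V(X)^m$.  Form a line by fixing all coordinates but one and sending each
role $x$ to the point with $x$ in the free coordinate.  There are $mq^{m-1}$
lines, and (F1)--(F3) are immediate.  Two points are collinear when they differ
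in exactly one coordinate, so at most $q$ points are collinear with two given
points.  We thus have an $m$-frame whose graph is $X^m$, and
Theorem~\ref{thm:frame} applies.
\end{proof}

\subsection{Euclidean spaces}

We prove Theorem~\ref{thm:main} in a more general form.  For a set $A$ of
positive numbers and $S\subseteq\RR^d$, let $U_A(S)$ be the graph on $S$ whose
edges are the pairs at a distance in $A$.  It is well known that unit distance
graphs are closed under Cartesian products (see~\cite{HP}).  We include the
short argument, since we must also exclude unwanted edges.

\begin{lemma}\label{lem:product}
Let $A$ be countable, and let $S,S'\subseteq\RR^d$ be finite, where $d\ge2$.
For almost every rotation $\theta$, the graph $U_A(S+\theta S')$ is isomorphic
to $U_A(S)\cart U_A(S')$.
\end{lemma}

\begin{proof}
Let $a$ be a difference of two distinct points of $S$, and let $a'$ be a
difference of two distinct points of $S'$.  For a uniformly random rotation
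$\theta$, the vector $\theta a'$ is uniform on a sphere.  Since $d\ge2$, the
inner product $\langle a,\theta a'\rangle$ takes any given value with
probability $0$.  Hence almost surely $|a+\theta a'|\notin A\cup\{0\}$ for all
such $a$ and $a'$.  The sums $s+\theta s'$ are then distinct, and two of them
can be adjacent only when they have the same $s$ or the same $s'$.  In that
case their distance is the distance in the other factor.
\end{proof}

\begin{theorem}\label{thm:dist}
Let $d\ge2$, and let $A$ be countable.  If $U_A(\RR^d)$ is not $k$-colorable,
then for each $g$ there is a finite set $S\subseteq\RR^d$ such that $U_A(S)$ is
$k$-degenerate and has chromatic number $k+1$, girth at least $g$, and maximum
degree bounded independently of $g$.
\end{theorem}

\begin{proof}
By~\cite{BE}, there is a finite set $S_0$ such that the graph $X=U_A(S_0)$ is
not $k$-colorable.  By Lemma~\ref{lem:product} and induction, for each $m$ some
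finite set $S_m$ has $U_A(S_m)$ isomorphic to $X^m$.  Let $S$ be the subset of
$S_m$ given by Theorem~\ref{thm:power}.
\end{proof}

Theorem~\ref{thm:main} is the case $A=\{1\}$.  For another example,
Davies~\cite{Da} proved that $U_A(\RR^2)$ has infinite chromatic number when
$A$ is the set of odd positive integers.  Hence finite point sets in the plane
can have odd distance graphs with arbitrarily large girth and chromatic number.

\subsection{The hyperbolic plane}

For $r>0$, let $\HH(r)$ be the graph on the hyperbolic plane that joins the
pairs at distance $r$.  Its chromatic number was studied by
Kloeckner~\cite{Kl}, and Exoo and Ismailescu~\cite{EI2} found a value of $r$
for which it is at least $5$.  We cannot add point sets here, but we can build
frames from a solvable group of isometries.

\begin{theorem}\label{thm:hyp}
If $\HH(r)$ is not $k$-colorable, then for each $g$ it has a finite
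$k$-degenerate subgraph with chromatic number $k+1$ and girth at least $g$.
\end{theorem}

\begin{proof}
By~\cite{BE}, some finite subgraph $X$ of $\HH(r)$ is not $k$-colorable; let
$q=|V(X)|$.  By Theorem~\ref{thm:frame}, it suffices to find for each $m$ an
$m$-frame for $X$ whose lines are restrictions of isometries.

We use the upper half-plane model.  Let $\Gamma$ be the group of
orientation-preserving isometries, and let $\Gamma_\infty$ be the stabilizer of
the boundary point $\infty$.  It consists of the maps $z\mapsto az+b$ with
$a>0$ and $b\in\RR$, and it acts simply transitively on the half-plane.  An
element of $\Gamma$ is determined by the images of two points.  Hence the set
$F$ of elements of $\Gamma$ that map at least two points of $V(X)$ into $V(X)$
is finite.

A nonidentity element of $\Gamma$ fixes at most two boundary points.  We can
therefore choose boundary points $\xi_1,\dots,\xi_m$, one at a time, so that
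$h\xi_i=\xi_j$ with $h\in F$ holds only when $i=j$ and $h$ is the identity.
Choose $\gamma_j\in\Gamma$ with $\gamma_j\xi_j=\infty$.  Fix a point $o$, and
let $Q$ be the finite subset of $\Gamma_\infty$ with
$Qo=\bigcup_j\gamma_jV(X)$.  The group $\Gamma_\infty$ is solvable, so it is
amenable as a discrete group.  By F{\o}lner's criterion, it has a finite
nonempty subset $\Phi$ with $|\Phi Q|\le2|\Phi|$.

Let $V=\Phi Qo$, and let the lines be the restrictions to $V(X)$ of the maps
$\phi\gamma_j$ with $\phi\in\Phi$ and $j\in[m]$.  Suppose that the images of
$V(X)$ under $\phi\gamma_i$ and $\phi'\gamma_j$ share two points.  Then
$h=(\phi'\gamma_j)^{-1}\phi\gamma_i$ lies in $F$ and sends $\xi_i$ to $\xi_j$,
so $i=j$ and $\phi=\phi'$.  This proves (F3).  It also shows that there are
$m|\Phi|$ distinct lines, and $m|\Phi|\ge|V|m/2$ gives (F1).  Simple
transitivity gives (F2).  Finally, collinear points are at one of at most
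$\binom q2$ distances, and two circles with distinct centers share at most two
points.  This gives (F4).
\end{proof}

\section{The sharpness of Theorem~\ref{thm:main}}\label{sec:sharp}

No subgraph of $U(\RR^d)$ has chromatic number above $\chi(\RR^d)$, and every
$(k-1)$-degenerate graph is $k$-colorable.  Thus neither the range of $k$ nor
the degeneracy in Theorem~\ref{thm:main} can be improved.  Every subgraph of
our graphs has average degree less than $2k$.  This is asymptotically optimal
as $k$ grows, since Kostochka and Stiebitz~\cite{KS} proved that every
triangle-free graph that is not $k$-colorable has a subgraph with average
degree at least $2k-o(k)$.  For abstract graphs, the bound $2(k-1)$ is achieved
in~\cite{AKRWZ}; we do not know whether unit distance graphs achieve it.

The proof gives no example of manageable size, and it does not determine
$\chi(\RR^d)$.  In Theorem~\ref{thm:hyp}, nonadjacent vertices of the subgraph
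may happen to be at distance $r$.  We also do not know how to construct frames
on the two-dimensional sphere, whose rotation group is not amenable as a
discrete group.

\end{document}
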